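\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\norm}[1]{\left\Vert {#1}\right\Vert}
\newcommand{\avg}[1]{\left\langle {#1}\right\rangle}
\newcommand{\ep}{\epsilon}
\newcommand{\C}{\mathbb C}
\newcommand{\Ex}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\db}{\overline\partial}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title[The positive Bergman projection on arbitrary planar domains]{The positive Bergman projection and weak-type estimates on arbitrary planar domains}
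\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\keywords{Bergman projection, weak-type estimates, Brownian excursions, harmonic measure}
\subjclass[2020]{30H20, 42B20, 31A15}

\begin{abstract}
We prove that the modulus of the Bergman kernel of an arbitrary open set $\Omega\subset\C$ defines an operator $\Pi_\Omega^+$ on $L^2(\Omega)$ whose norm is at most an absolute constant. We also solve the weak-type problem for the Bergman projection $\Pi_\Omega$ with no assumption on $\Omega$. For $1<p<\infty$, a weak-type $(p,p)$ bound for $\Pi_\Omega$ forces the strong-type bound for $\Pi_\Omega^+$. The weak-type $(1,1)$ bound is equivalent to $|K_\Omega(z,w)|\lesssim|z-w|^{-2}$. For $p\ne2$, one condition on harmonic measure characterizes these properties. As an application, we obtain bounds in Brennan's range on infinitely connected domains.
\end{abstract}

\maketitle

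\section{Introduction}

For an open set $\Omega\subset\C$, let $A^2(\Omega)$ be the space of square integrable analytic functions, $K_\Omega$ its reproducing kernel, and $A$ the area measure. The Bergman projection and the positive Bergman projection are
\[
\Pi_\Omega f(z)=\int_\Omega K_\Omega(z,w)f(w)\,dA(w),\qquad
\Pi^+_\Omega f(z)=\int_\Omega |K_\Omega(z,w)|f(w)\,dA(w).
\]
Such an operator $S$ is of weak-type $(p,p)$ if $\norm{Sf}_{L^{p,\infty}}\lesssim\norm f_{L^p}$ for $f\in L^p(\Omega)\cap L^2(\Omega)$.

Most of what is known about these operators concerns simply connected domains, where a conformal map $\psi\colon\mathbb D\to\Omega$ leads to a weighted problem on the disk. By the work of Bekoll\'e and Bonami \cite{BB78,Bek86}, for $1<p<\infty$, the operator $\Pi_\Omega$ is bounded on $L^p(\Omega)$ exactly when
\begin{equation}\label{e:Bp}
\sup_Q\Big(\frac1{|Q|}\int_Q|\psi'|^{2-p}\,dA\Big)^{1/p}\Big(\frac1{|Q|}\int_Q|\psi'|^{2-p'}\,dA\Big)^{1/p'}<\infty,
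\end{equation}
where $Q$ runs over Carleson boxes. Hedenmalm \cite{Hed02} connected the universal range of $p$ with Brennan's conjecture, which has now been proved \cite{Ope26,BIPS26}.

Green, Stockdale, Sweeting, and Wagner \cite{GSSW26} studied weak-type bounds on simply connected domains. They found a necessary condition and several sufficient conditions, and left the characterization open for $p\ne2$. They also noted that they knew of no estimate separating $\Pi_\Omega$ from $\Pi_\Omega^+$. Beyond the simply connected case, there are $L^p$ bounds under regularity assumptions on the domain \cite{Bur80}, and there are integrability results for $K_\Omega(\cdot,w)$, together with domains on which the exponent $2$ cannot be improved \cite{Che17}.

In this paper, we treat all planar open sets. Our first main result is a universal inequality.

\begin{theorem}\label{thm:L2}
There is an absolute constant $C_0$ such that, for every open set $\Omega\subset\C$ and all $f,g\in L^2(\Omega)$,
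\[
\int_\Omega\int_\Omega|K_\Omega(z,w)|\,|f(z)|\,|g(w)|\,dA(z)\,dA(w)\le C_0\norm f_{L^2(\Omega)}\norm g_{L^2(\Omega)}.
\]
\end{theorem}

The inequality is conformally invariant, so for simply connected domains it is the classical estimate on the disk. The point is that neither the connectivity nor the moduli of $\Omega$ enter. To our knowledge, even the finiteness of the left side was unknown in general. No such constant exists for domains in $\C^2$; see Remark \ref{r:C2}.

Our second main result covers all exponents.

\begin{theorem}\label{thm:weak}
Let $\Omega\subset\C$ be any open set.
\begin{itemize}
\item[I.] If $1<p<\infty$ and $\Pi_\Omega$ is of weak-type $(p,p)$, then $\Pi_\Omega^+$ is bounded on $L^p(\Omega)$.
\item[II.] $\Pi_\Omega$ is of weak-type $(1,1)$ if and only if $\Pi_\Omega^+$ is, and if and only if
\begin{equation}\label{e:size}
|K_\Omega(z,w)|\lesssim|z-w|^{-2},\qquad z,w\in\Omega.
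\end{equation}
\end{itemize}
\end{theorem}

In particular, on a simply connected domain, \eqref{e:Bp} characterizes the weak-type $(p,p)$ bound for $p>1$. The necessary condition of \cite{GSSW26} is therefore not sufficient; see Example \ref{ex:sector}.

\subsection{Necessary and sufficient conditions}
Write $E=\C\setminus\Omega$. Relatively closed polar sets have zero area and are removable for $A^2$ \cite{Car67}. Thus $\Pi_\Omega=0$ if $E$ is polar. Otherwise, we may add to $\Omega$ every point near which $E$ is polar without changing $\Pi_\Omega$ or $\Pi_\Omega^+$. The resulting set is \emph{reduced}: $E$ is nonempty, and every open disk which meets $E$ does so in a nonpolar set.

Let $\delta(z)=\operatorname{dist}(z,E)$ and $d=\diam E\in(0,\infty]$. A \emph{boundary disk} is a disk $B=D(x,r_B)$ with $x\in E$ and $r_B<d/16$. Let $h_B$ be the harmonic measure of $\Omega\cap\partial(2B)$ in $\Omega\cap2B$. For $2\le q\le\infty$, our condition is
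\begin{equation}\label{e:H}
[\Omega]_q:=\sup_B\ r_B^{1-2/q}\norm{h_B/\delta}_{L^q(B\cap\Omega)}<\infty,
\end{equation}
where $B$ runs over boundary disks. Recall that $E$ is \emph{uniformly perfect} if there is $c>0$ such that $a\ge c|x-y|$ whenever $x,y\in E$, $a>0$, and $\{a<|z-x|<|y-x|\}\subset\Omega$.

\begin{theorem}\label{thm:summ}
Let $\Omega\subset\C$ be a reduced open set, $1\le p<\infty$, $p\ne2$, and $q=\max\{p,p'\}$. The following are equivalent:
\begin{itemize}
\item[A.] $[\Omega]_q<\infty$;
\item[B.] $\Pi_\Omega$ is of weak-type $(p,p)$;
\item[C.] $\Pi_\Omega^+$ is of weak-type $(p,p)$;
\item[D.] if $p>1$, $\Pi_\Omega^+$ is bounded on $L^s(\Omega)$ for all $s$ in a neighborhood of $[q',q]$; if $p=1$, \eqref{e:size} holds.
\end{itemize}
These conditions hold for some $p\neq2$ if and only if $E$ is uniformly perfect.
\end{theorem}

Hence the set of $p\in(1,\infty)$ for which $\Pi_\Omega$ is bounded is either $\{2\}$ or an open interval. This settles the planar case of Problem 4 in \cite{Zey20}.

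The strong-type part of Theorem \ref{thm:summ} has close relatives in elliptic theory. Shen \cite{She05} and Auscher and Coulhon \cite{AC05} characterized bounds for Riesz transforms by reverse H\"older inequalities, on Lipschitz domains and on manifolds with a Poincar\'e inequality. Kilpel\"ainen and Koskela \cite{KK94} derived higher integrability of gradients from a capacity density condition. Our main concern here is with weak-type hypotheses and with the positive operator.

Condition \eqref{e:H} is stable under approximation. Say that $E$ is \emph{$\eta$-connected at scale $r$} if from each $x\in E$ one can leave $D(x,r)$ by finitely many steps in $E$, each shorter than $\eta r$.

\begin{theorem}\label{thm:Brennan}
For each $2<q<4$ there is $\eta>0$ with the following property. Suppose that $E$ is $\eta$-connected at all scales $r<d/2$, or that $\Omega$ is bounded and $E$ is $\eta$-connected at all sufficiently small scales. Then $\Pi_\Omega^+$ is bounded on $L^p(\Omega)$ for $q'\le p\le q$.
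\end{theorem}

This applies even to totally disconnected sets $E$, such as the middle-$\ep$ Cantor set with $\ep$ small. The slit plane shows that $q=4$ cannot be allowed. Only this theorem uses the solution of Brennan's conjecture.

\subsection{Domination by Brownian excursions}
On the disk, one controls $\Pi^+_{\mathbb D}$ by a sum of rank one operators indexed by Carleson boxes \cite{PR13}. When $E$ is uniformly perfect, the Green function and Hardy's inequality provide a substitute. For other domains that form of Hardy's inequality fails, and Theorem \ref{thm:summ} leaves no other exponents to interpolate between.

We replace the Carleson boxes by Brownian excursions. To an excursion with endpoints $\xi,\xi'\in\partial\Omega$ and diameter $R$, we attach the function
\[
e_z=\big(|\xi-z|^{-1}+|\xi'-z|^{-1}\big)\mathbf 1_{\{|\xi-z|\le 2^{12}R\}}.
\]
We show that $|K_\Omega(z,w)|$ is dominated by the integral of $e_ze_w$ over all excursions. Then we control $\int e_zf(z)\,dA(z)$ by the oscillation of a Riesz potential of $f$ along the excursion, and apply a martingale inequality.

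\subsection{Organization}
Section \ref{s:prelim} contains the potential theory that we need. We prove the necessity of \eqref{e:H} in Section \ref{s:nec} and its sufficiency in Section \ref{s:suff}. Section \ref{s:exc} contains the proof of Theorem \ref{thm:L2}, which is independent of those two sections. Theorem \ref{thm:Brennan} and other applications are in Section \ref{s:RC}. The Appendix treats the neighborhood of infinity when $E$ is compact.

\section{Preliminaries}\label{s:prelim}

We abbreviate $K=K_\Omega$ and $\Pi=\Pi_\Omega$. Functions on $\Omega$ are extended by zero unless we say otherwise. We write $\kappa D$ for the concentric dilate of a disk $D$, and $\avg f_{q,D}=|D|^{-1/q}\norm f_{L^q(D)}$, omitting $q$ when $q=1$. Let $M$ be the Hardy--Littlewood maximal operator. If $D_j$ are disks, $S_j\subset D_j$, $|S_j|\gtrsim|D_j|$, and $a_j\ge0$, then duality and the boundedness of $M$ give
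\begin{equation}\label{e:dilate}
\Big\|\sum a_j\mathbf 1_{D_j}\Big\|_{L^q}\lesssim\Big\|\sum a_j\mathbf 1_{S_j}\Big\|_{L^q},\qquad 1<q<\infty.
\end{equation}
In Sections \ref{s:prelim}--\ref{s:suff}, $\Omega$ is reduced, and implied constants depend only on the exponents and the constants in the hypotheses. All hypotheses are invariant under similarities.

\subsection{Harmonic measure}
For open $U$, let $\cH(U)$ consist of the nonnegative continuous functions on $U$ which vanish on $E\cap U$ and are harmonic in $\Omega\cap U$. They are subharmonic in $U$. Put
\[
\Omega'=\{z\in\Omega\colon\delta(z)<4d\},\qquad \Omega''=\{z\in\Omega\colon\delta(z)<5d\}.
\]
Both sets equal $\Omega$ when $E$ is unbounded. A uniformly perfect set satisfies the capacity density condition \cite{Pom79}, which has the following known consequences \cite{Anc86}.

\begin{lemma}\label{l:UP}
If $E$ is uniformly perfect, then every point of $\partial\Omega$ is regular, and there is $\alpha>0$ such that
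\begin{equation}\label{e:holder}
h_B\lesssim(\delta/r_B)^\alpha\quad\text{on }B
\end{equation}
for every boundary disk $B$. Moreover, for $u\in W^{1,2}$ with compact support in $\Omega$,
\begin{equation}\label{e:hardy}
\norm{u/\delta}_{L^2(\Omega'')}\lesssim\norm{\nabla u}_{L^2}.
\end{equation}
\end{lemma}

Hardy's inequality \eqref{e:hardy} is usually stated for unbounded $E$. For compact $E$, apply that case to $\Omega\cap D(x,20d)$, $x\in E$, and a cutoff of $u$. The error term is controlled by the Poincar\'e inequality for functions vanishing on a set of positive capacity.

Suppose that $E$ is uniformly perfect. Then $h_B\in\cH(2B)$, and by the maximum principle,
\begin{equation}\label{e:max}
u\le\big(\sup\nolimits_{2B}u\big)h_B\ \text{ on }2B\qquad\text{if }u\in\cH(U)\text{ and }\overline{2B}\subset U.
\end{equation}
Taking an $r_B/16$-net in $E$, we obtain the following covering property.
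\begin{itemize}
\item[($*$)] The set $\frac32B\cap\{\delta<r_B/16\}$ is covered by boundedly many boundary disks $B'$ of radius $r_B/8$, on each of which $h_B\le h_{B'}$.
\end{itemize}
In particular, \eqref{e:holder} holds on $\frac32B$, and
\begin{equation}\label{e:enlarge}
r_B\avg{h_B/\delta}_{q,\frac32B}\lesssim1+[\Omega]_q.
\end{equation}

\subsection{The Green operator}
Let $G$ be the Green function of $-\Delta$ in $\Omega$. Schiffer's formula \cite{Sch46} states that
\begin{equation}\label{e:schiffer}
K(z,w)=-4\,\partial_z\partial_{\bar w}G(z,w),\qquad z\ne w.
\end{equation}
It passes from smooth domains to general ones, since both kernels converge locally uniformly along an exhaustion. Let $T$ be the integral operator with kernel
\[
k(z,w)=\frac{G(z,w)}{\delta(z)\delta(w)}.
\]

\begin{lemma}\label{l:T}
We have $|K|\lesssim k$. If $E$ is uniformly perfect, then $T$ is bounded on $L^2(\Omega'')$.
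\end{lemma}

\begin{proof}
Assume that $\delta(z)\ge\delta(w)$. If $|z-w|\ge\delta(z)/2$, then $G$ is nonnegative and separately harmonic on $D(z,\delta(z)/4)\times D(w,\delta(w)/4)$. Differentiating the Poisson formula in both variables, as in \cite{Che17}, gives $|K|\lesssim k$. Otherwise, $G(z,w)\ge\frac1{2\pi}\log2$, while $|K(z,w)|^2\le K(z,z)K(w,w)\le(\pi\delta(z)\delta(w))^{-2}$.

Let $f\ge0$ be bounded with compact support in $\Omega''$. In a smoothly bounded $U\Subset\Omega$, solve $-\Delta u=f/\delta$ with zero boundary values. By \eqref{e:hardy},
\[
\norm{u/\delta}_{L^2(\Omega'')}^2\lesssim\norm{\nabla u}_{L^2}^2=\int\frac u\delta f\,dA\le\norm{u/\delta}_{L^2(\Omega'')}\norm f_{L^2}.
\]
As $U$ increases to $\Omega$, $u/\delta$ increases to $Tf$.
\end{proof}

\subsection{Test functions}
For real $\chi\in C_c^\infty(\C)$, let $H\chi$ be the integral of $\chi$ against harmonic measure in $\Omega$, extended by $\chi$ on $E$. It depends only on $\chi|_E$. On $\Omega$, set
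\[
L\chi=(\chi-H\chi)/\delta.
\]

\begin{lemma}\label{l:grad}
We have $H\chi\in W^{1,2}_{\rm loc}(\C)$, $\norm{\nabla H\chi}_{L^2(\C)}\le\norm{\nabla\chi}_{L^2(\C)}$, and $\partial H\chi=\Pi(\partial\chi)$ in $\Omega$. Let $Y=L^q$ or $Y=L^{q,\infty}$, where $2<q<\infty$. If $\Pi(\partial\chi)\in Y$, then $H\chi$ is continuous on $\C$ and
\[
\norm{\nabla H\chi}_Y+\norm{L\chi}_Y\lesssim\norm{\nabla\chi}_Y+\norm{\Pi(\partial\chi)}_Y.
\]
\end{lemma}

\begin{proof}
Exhaust $\Omega$ by smoothly bounded sets $U_n\Subset\Omega$, and let $v_n$ be the harmonic replacement of $\chi$ in $U_n$. Then $v_n\to H\chi$ boundedly and $\norm{\nabla v_n}_{L^2}\le\norm{\nabla\chi}_{L^2}$, so the gradients converge weakly. Since $\chi-v_n$ has compact support in $\Omega$, integration by parts gives $\partial(\chi-v_n)\perp A^2(\Omega)$. Hence $\partial\chi-\partial H\chi\perp A^2(\Omega)$, while $\partial H\chi\in A^2(\Omega)$. This proves the first assertion.

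The bound for $\nabla H\chi$ follows because $H\chi$ is real and $\nabla H\chi=\nabla\chi$ a.e.\ on $E$. By Morrey's inequality, $H\chi$ has a continuous representative. It equals $\chi$ at interior points of $E$ and at regular boundary points. By Kellogg's theorem, the remaining points of $E$ form a polar set. Since $\Omega$ is reduced, the representative equals $\chi$ on all of $E$, so it is $H\chi$.

Finally, fix $2<s<q$. The function $u=\chi-H\chi$ has a zero in $D(z,2\delta(z))$. Morrey's inequality on that disk gives $|L\chi|\lesssim M(|\nabla u|^s)^{1/s}$, and the bound for $L\chi$ follows.
\end{proof}

For each disk $D$ of radius $r$, fix $\chi_D\in C_c^\infty(\frac32D)$ with $0\le\chi_D\le1$, $\chi_D=1$ on $\frac54D$, and $|\nabla\chi_D|\lesssim1/r$.

\begin{lemma}\label{l:below}
If $E$ is uniformly perfect and $B$ is a boundary disk, then $h_B\lesssim1-H\chi_B$ on $2B$. In particular, $h_B/\delta\lesssim L\chi_B$ on $B\cap\Omega$.
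\end{lemma}

\begin{proof}
Let $B=D(x,r)$. By uniform perfectness, there is $y\in E$ with $4r\le|y-x|\lesssim r$. The function $H\chi_B$ is at most $1$ and belongs to $\cH(\C\setminus\frac32\overline B)$. By \eqref{e:max} and \eqref{e:holder} for $D(y,r)$, it is at most $1/2$ on a disk $D(y,cr)$. The harmonic measure of that disk in the exterior of $\frac32B$ is bounded below on $\partial(2B)$. By subharmonicity, $1-H\chi_B\gtrsim1$ on $\partial(2B)$. Now apply the maximum principle in $\Omega\cap2B$.
\end{proof}

\section{\texorpdfstring{Necessity of condition \eqref{e:H}}{Necessity}}\label{s:nec}

We begin with two ways of testing. If $\Pi$ is of weak-type $(p,p)$ with $1<p<2$, then $\int_{\frac32D}|\Pi g|\,dA\lesssim|D|^{1/p'}\norm g_{L^p}$ for each disk $D$ of radius $r$. Since $\Pi$ is self-adjoint,
\begin{equation}\label{e:dual}
\norm{\Pi(\partial\chi_D)}_{L^{p'}}\lesssim r^{2/p'-1}.
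\end{equation}
Next, $K(\cdot,w)$ is the projection of $\mathbf 1_D/|D|$ for a small disk $D$ centered at $w$. So the weak-type $(1,1)$ bound implies
\begin{equation}\label{e:W}
\sup_{z\in\Omega}\norm{K(z,\cdot)}_{L^{1,\infty}}<\infty.
\end{equation}
Clearly \eqref{e:size} also implies \eqref{e:W}.

\begin{lemma}\label{l:necUP}
Each of the following implies that $E$ is uniformly perfect:
\begin{itemize}
\item[(i)] $\Pi$ is of weak-type $(p,p)$ for some $p\in(1,\infty)\setminus\{2\}$;
\item[(ii)] \eqref{e:W} holds;
\item[(iii)] $[\Omega]_q<\infty$ for some $q>2$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $0,y\in E$, $|y|=1$, and $\{a<|z|<1\}\subset\Omega$, where $0<a<1/100$. We must bound $a$ from below.

Assume (iii), and take $B=D(0,1/20)$. Comparison with $\log(|z|/a)$ gives $h_B\gtrsim1/\log(1/a)$ on $\{2a<|z|<3a\}$. Thus $[\Omega]_q\gtrsim a^{2/q-1}/\log(1/a)$, which suffices.

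In the other cases, let $\chi=\chi_{D(0,1/2)}$. We claim that $\norm{\Pi(\partial\chi)}_{L^{q,\infty}}\lesssim1$ for some $2<q<\infty$. Under (i), this follows from the hypothesis or from \eqref{e:dual}. Under (ii), the subharmonicity of $|K(z,\cdot)|^{1/2}$ and Kolmogorov's inequality give $|K(z,w)|\lesssim\delta(w)^{-2}$. Since $\delta\ge1/4$ on $\supp\nabla\chi$, the function $\Pi(\partial\chi)$ is bounded in $L^\infty\cap L^2$, and the claim holds with $q=4$.

By Lemma \ref{l:grad} and Morrey's inequality, $H\chi$ is H\"older continuous on $D(0,2)$ with a uniform constant. As $H\chi(0)=1$ and $H\chi(y)=0$, we have $H\chi>2/3$ on $D(0,c)$ and $H\chi<1/3$ on $D(y,c)$. The Poincar\'e inequality gives $\norm{\nabla H\chi}_{L^2}\gtrsim1$.

On the other hand, let $\theta$ be smooth, with $\theta=0$ on $(-\infty,0]$ and $\theta=1$ on $[1,\infty]$. The function $\tilde\chi(z)=\theta(\log|z|/\log a)$ agrees with $\chi$ on $E$. Therefore $\norm{\nabla H\chi}_{L^2}^2\le\norm{\nabla\tilde\chi}_{L^2}^2\lesssim1/\log(1/a)$, and $a\gtrsim1$.
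\end{proof}

\begin{proposition}\label{p:small}
If $1<p<2$ and $\Pi$ is of weak-type $(p,p)$, then $[\Omega]_{p'}\lesssim1$.
\end{proposition}

\begin{proof}
By Lemmas \ref{l:necUP}, \ref{l:below}, and \ref{l:grad}, together with \eqref{e:dual},
\[
\norm{h_B/\delta}_{L^{p'}(B)}\lesssim\norm{L\chi_B}_{L^{p'}}\lesssim r_B^{2/p'-1}.\qedhere
\]
\end{proof}

Above the exponent $2$, a single test function gives only the weak-type version of \eqref{e:H}. We test at many scales at once, with random signs.

\begin{proposition}\label{p:large}
If $2<q<\infty$ and $\Pi$ is of weak-type $(q,q)$, then $[\Omega]_q\lesssim1$.
\end{proposition}

\begin{proof}
By Lemmas \ref{l:necUP} and \ref{l:grad}, $E$ is uniformly perfect and
\begin{equation}\label{e:Lweak}
\norm{L\chi}_{L^{q,\infty}}\lesssim\norm{\nabla\chi}_{L^q}
\end{equation}
for all real $\chi\in C_c^\infty(\C)$. For $n\ge0$, put
\[
m_n=\sup_B\ 2^{nq}r_B^{-2}\,|\{z\in B\colon r_Bh_B(z)>2^n\delta(z)\}|\le\pi2^{nq},\qquad S_n=\sum_{j=0}^nm_j.
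\]
We will show that
\begin{equation}\label{e:recur}
m_n\le Cn^{-q/2}S_n,\qquad n\ge6.
\end{equation}
Then $S_n\le(1-Cn^{-q/2})^{-1}S_{n-1}$ for large $n$. Since $q>2$, the sequence $S_n$ is bounded, and $[\Omega]_q^q\lesssim1+\sum m_n\lesssim1$.

Fix $B$, normalize $r_B=1$, and write $h=h_B$. Let $X$ be a compact subset of $\{z\in B\colon h(z)>2^n\delta(z)\}$, and let $6\le j\le n$. Given $z\in X$, choose a nearest point $x\in E$. The continuous function $t\mapsto t^{-1}\max_{\overline D(x,t)}h$ exceeds $2^n$ at $t=\delta(z)$ and is at most $1/t$. Let $\rho$ be the largest $t\le1/4$ at which it equals $2^j$. Then $\delta(z)<\rho\le2^{-j}$, and
\begin{equation}\label{e:stop}
h\le2^jt\ \text{ on }D(x,t),\qquad\rho\le t\le1/4.
\end{equation}
The disk $D=D(x,2\rho)$ contains $z$. By subharmonicity, it also contains a disk of radius $\rho$ on which the mean of $h$ is at least $2^j\rho$. Since $h\le2^{j+1}\rho$ there, we have $h>2^{j-1}\rho$ on a third of that disk. As $\delta<2\rho$ on $D$,
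\[
|D|\le12\,|D\cap\{h>2^{j-2}\delta\}|.
\]
Set $\chi_{j,D}=2^j\rho\,\chi_{3D}$. By \eqref{e:max}, \eqref{e:stop} with $t=12\rho$, and Lemma \ref{l:below},
\begin{equation}\label{e:atom}
h/\delta\lesssim L\chi_{j,D}\ \text{ on }3D\cap\Omega,\qquad|\nabla\chi_{j,D}|\lesssim2^j\mathbf 1_{5D}.
\end{equation}

For each $j$, use Vitali's lemma to select a finite disjoint family $\mathcal F_j$ of these disks whose triples cover $X$. By ($*$),
\[
\sum_{D\in\mathcal F_j}|D|\le12\,|\tfrac32B\cap\{h>2^{j-2}\delta\}|\lesssim2^{-jq}m_{j-5}.
\]
Let $\chi=\sum_{j=6}^n\sum_{D\in\mathcal F_j}\pm\chi_{j,D}$, with independent random signs. A sum of distinct powers of $2$ is at most twice its largest term, so \eqref{e:dilate} gives
\[
\norm{\nabla\chi}_{L^q}^q\lesssim\Big\|\sum_j2^j\sum_{D\in\mathcal F_j}\mathbf 1_D\Big\|_{L^q}^q\lesssim\sum_j2^{jq}\sum_{D\in\mathcal F_j}|D|\lesssim S_n.
\]
By \eqref{e:atom}, at each point of $X$ at least $n-5$ of the functions $L\chi_{j,D}$ are $\gtrsim2^n$. Khintchine's inequality and \eqref{e:Lweak} now yield
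\[
n^{1/2}2^n|X|\lesssim\Ex\int_X|L\chi|\,dA\lesssim|X|^{1-1/q}S_n^{1/q}.
\]
Taking the supremum over $X$ and $B$ proves \eqref{e:recur}.
\end{proof}

At $p=1$, we replace duality by an absorption argument.

\begin{proposition}\label{p:one}
If \eqref{e:W} holds, then $[\Omega]_\infty\lesssim1$.
\end{proposition}

\begin{proof}
By Lemma \ref{l:necUP}, $E$ is uniformly perfect. Fix $0<\ep<1$, and let $\Lambda\in[1,1/\ep]$ be the least number such that $h_B\le\Lambda(\ep+\delta/r_B)$ on $B$ for all boundary disks. It suffices to bound $\Lambda$ independently of $\ep$.

Fix $B$, normalize $r_B=1$, and let $Z=\Omega\cap\supp\nabla\chi_B$. We claim that
\begin{equation}\label{e:L2ann}
\norm{K(\zeta,\cdot)}_{L^2(Z)}\lesssim S:=\Lambda\big(1+\ep/\delta(\zeta)\big),\qquad\zeta\in\Omega\cap\tfrac98B.
\end{equation}
Let $f\ge0$ be bounded with compact support in $Z$, and $\norm f_{L^2}\le1$. Then $u=\delta\,Tf$ belongs to $\cH(\frac54B)$. By Lemma \ref{l:T} and subharmonicity, $u\lesssim1$ on $\frac65B$. If $\delta(\zeta)<1/50$, apply \eqref{e:max} to the boundary disk of radius $1/50$ centered at a point of $E$ nearest to $\zeta$. This gives $u(\zeta)\lesssim\Lambda(\ep+\delta(\zeta))$, which is trivial for the other $\zeta$. Thus $Tf(\zeta)\lesssim S$, and \eqref{e:L2ann} follows from $|K|\lesssim k$.

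Combining \eqref{e:W} with \eqref{e:L2ann}, and using Lemma \ref{l:grad},
\[
|\nabla H\chi_B(\zeta)|\lesssim\int_Z|K(\zeta,\cdot)|\,dA\lesssim\int_0^\infty\min\Big\{1,\frac1\lambda,\frac{S^2}{\lambda^2}\Big\}\,d\lambda\lesssim1+\log S\lesssim S^{1/2}.
\]
Let $z\in B\cap\Omega$ with $\delta(z)<1/8$. Integrate along the segment from $z$ to a nearest point of $E$, where $H\chi_B=1$. By Lemma \ref{l:below},
\[
h_B(z)\lesssim\Lambda^{1/2}\int_0^{\delta(z)}(1+\ep/t)^{1/2}\,dt\lesssim\Lambda^{1/2}(\ep+\delta(z)).
\]
The resulting bound is trivial if $\delta(z)\ge1/8$. Hence $\Lambda\lesssim\Lambda^{1/2}$.
\end{proof}

\section{Green operator estimates}\label{s:suff}

By Lemma \ref{l:T}, upper bounds for $\Pi_\Omega^+$ reduce to upper bounds for $T$. We first restate \eqref{e:H} as a reverse H\"older inequality.

\begin{lemma}\label{l:RH}
Let $E$ be uniformly perfect. Then $[\Omega]_2<\infty$. If $2\le q\le\infty$ and $[\Omega]_q<\infty$, then
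\begin{equation}\label{e:RH}
\avg{u/\delta}_{q,D}\lesssim\avg{u/\delta}_{12D}
\end{equation}
for every disk $D$ of radius less than $d/48$ and every $u\in\cH(12D)$. If also $q<\infty$, then $[\Omega]_s<\infty$ for some $s>q$.
\end{lemma}

\begin{proof}
Apply \eqref{e:hardy} to $\chi_B(h_B-t)_+$ for $t>0$. Its energy is bounded, by Caccioppoli's inequality for the subharmonic function $(h_B-t)_+$. Letting $t\to0$ gives $[\Omega]_2<\infty$.

Let $D=D(z,\rho)$. If $\delta(z)\ge2\rho$, then \eqref{e:RH} follows from Harnack's inequality. Otherwise, there is a boundary disk $B$ of radius $3\rho$ with $D\subset B$ and $3B\subset12D$. By \eqref{e:max} and subharmonicity,
\[
\avg{u/\delta}_{q,D}\lesssim\rho^{-1}\sup\nolimits_{2B}u\lesssim\rho^{-1}\avg u_{3B}\lesssim\avg{u/\delta}_{12D}.
\]

Finally, $h_B/\delta$ lies in $L^q(\frac32B)$ by \eqref{e:enlarge}, and it satisfies \eqref{e:RH} whenever $12D\subset\frac32B$. Gehring's lemma \cite[Chapter V]{Gia83} provides $s>q$, independent of $B$, such that $\avg{h_B/\delta}_{s,B}\lesssim\avg{h_B/\delta}_{q,\frac32B}\lesssim1/r_B$.
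\end{proof}

The next argument is a Calder\'on--Zygmund decomposition which uses no smoothness of the kernel, in the spirit of \cite{BK03}.

\begin{proposition}\label{p:CZ}
Let $1\le p<2$ and $[\Omega]_{p'}<\infty$. Then $T$ maps $L^p(\Omega')$ to $L^{p,\infty}(\Omega')$. If $p=1$, then $k(z,w)\lesssim|z-w|^{-2}$ on $\Omega'\times\Omega'$.
\end{proposition}

\begin{proof}
By Lemma \ref{l:necUP}, $E$ is uniformly perfect. Let $f\ge0$ have norm one in $L^p(\Omega')$, and let $\lambda>0$. Let $Q_j$ be the maximal dyadic squares on which the mean of $f^p$ exceeds $\lambda^p$, and let $D_j$ be their circumscribed disks. Then $\sum|Q_j|\le\lambda^{-p}$. If some $D_j$ has radius at least $d/48$, then $|\Omega'|\lesssim d^2\lesssim\lambda^{-p}$, and there is nothing to prove.

Otherwise, $\Omega\cap12D_j\subset\Omega''$ for all $j$. For $z\notin12D_j$ we have $G(z,\cdot)\in\cH(12D_j)$, so H\"older's inequality and \eqref{e:RH} give
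\[
T(f\mathbf 1_{Q_j})(z)\lesssim\lambda|D_j|\avg{k(z,\cdot)}_{p',D_j}\lesssim\lambda\,T\mathbf 1_{12D_j}(z).
\]
Hence $Tf\lesssim Tg$ outside $\bigcup12D_j$, where
\[
g=f\mathbf 1_{\C\setminus\bigcup Q_j}+\lambda\sum\mathbf 1_{\Omega\cap12D_j}.
\]
By \eqref{e:dilate}, $\norm g_{L^2}^2\lesssim\lambda^{2-p}$. Lemma \ref{l:T} and Chebyshev's inequality give $|\Omega'\cap\{Tf>\lambda\}|\lesssim\lambda^{-p}$.

For $p=1$, let $D_1,D_2$ be the disks of radius $\rho=|z-w|/500<d/48$ about $z,w$. Applying \eqref{e:RH} in each variable, and then Lemma \ref{l:T},
\[
k(z,w)\lesssim\rho^{-4}\int_{12D_1}T\mathbf 1_{12D_2}\,dA\lesssim\rho^{-2}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:summ}]
Clearly C implies B, and B implies A by Propositions \ref{p:small}--\ref{p:one}. If $p>1$, then D implies C. If $p=1$, then D implies A by Proposition \ref{p:one}.

Assume A. If $p=1$, Proposition \ref{p:CZ} gives C and D on $\Omega'$. If $p>1$, Lemmas \ref{l:necUP} and \ref{l:RH} give $[\Omega]_s<\infty$ for some $s>q$. Then $T$ is of weak-type $(s',s')$ on $\Omega'$. By interpolation with $L^2$ and symmetry, $T$ is bounded on $L^t(\Omega')$ for $s'<t<s$. This finishes the proof of the equivalence when $E$ is unbounded. For compact $E$, Lemma \ref{l:tail} handles the rest of the kernel.

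The last assertion follows from Lemmas \ref{l:necUP} and \ref{l:RH}.
\end{proof}

\section{Brownian excursion estimates}\label{s:exc}

We now prove Theorem \ref{thm:L2}. The operator $\Pi_\Omega^+$ is a direct sum over the components of $\Omega$, and Bergman kernels converge along exhaustions. By Fatou's lemma, we may assume that $\Omega$ is a bounded domain with smooth boundary. All implied constants in this section are absolute.

Let $X_t$ be Brownian motion with generator $\Delta$, and let $\Ex_x$ denote expectation when $X_0=x$. Let $\tau$ be the exit time from $\Omega$, and put
\[
\Gamma=X_{[0,\tau]},\qquad R=\diam\Gamma,\qquad e_z=\Big(\frac1{|X_0-z|}+\frac1{|X_\tau-z|}\Big)\mathbf 1_{\{|X_0-z|\le2^{12}R\}}.
\]
We use an approximation of the excursion measure; see \cite{Law05} for the measure itself. Fix $z_0\in\Omega$, and write $G_0=G(\cdot,z_0)$. For small $\ep>0$, let $\nu_\ep$ be the measure $\ep^{-1}|\nabla G_0|\,ds$ on $\{G_0=\ep\}$, and set $\Ex^\ep=\int\Ex_x\,d\nu_\ep(x)$. The Green potential of $\nu_\ep$ is $\min\{1,G_0/\ep\}\le1$. Consequently,
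\begin{equation}\label{e:occ}
\Ex^\ep\int_0^\tau\phi(X_t)\,dt\le\int_\Omega\phi\,dA,\qquad\phi\ge0.
\end{equation}
Let $\partial_n$ be the inner normal derivative. Suppose that $\theta$ is continuous near $\partial\Omega$, and that near $\partial\Omega\cap\supp\theta$ the function $u$ is $C^1$ up to the boundary and vanishes on it. Since $u/G_0\to\partial_nu/|\nabla G_0|$ at the boundary,
\begin{equation}\label{e:flux}
\lim_{\ep\to0}\int\theta|u|\,d\nu_\ep=\int_{\partial\Omega}\theta|\partial_nu|\,ds.
\end{equation}

The theorem follows from two estimates.

\begin{proposition}\label{p:dom}
For distinct $z,w\in\Omega$, we have $|K(z,w)|\lesssim\liminf_{\ep\to0}\Ex^\ep[e_ze_w]$.
\end{proposition}

\begin{proposition}\label{p:emb}
For $f\ge0$, we have $\Ex^\ep\big[\big(\int e_zf(z)\,dA(z)\big)^2\big]\lesssim\norm f_{L^2}^2$.
\end{proposition}

\begin{proof}[Proof of Theorems \ref{thm:L2} and \ref{thm:weak}]
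For $f,g\ge0$, Proposition \ref{p:dom} and Fatou's lemma give
\[
\iint|K(z,w)|f(z)g(w)\,dA\,dA\lesssim\liminf_{\ep\to0}\Ex^\ep\Big[\int e_zf(z)\,dA(z)\int e_wg(w)\,dA(w)\Big].
\]
The Cauchy--Schwarz inequality and Proposition \ref{p:emb} prove Theorem \ref{thm:L2}. This is the case $p=2$ of Theorem \ref{thm:weak}. The other cases follow from Theorem \ref{thm:summ} after passing to a reduced set.
\end{proof}

\subsection{Domination of the kernel}

\begin{proof}[Proof of Proposition \ref{p:dom}]
By scaling, assume that $w=0$ and $|z|=1$. Denote the lower limit by $\cN$, and write $D_t=D(0,t)$. All radii $t$ below lie in $[2^{-9},1/2]$.

For $x\in\Omega\cap D_t$, let $h_t(x)$ be the probability that $X$ reaches $\partial D_t$ before time $\tau$. Extended by zero, $h_t$ is subharmonic in $D_t$, with $\Delta h_t=\partial_nh_t\,ds$. Let $\lambda_t$ be the equilibrium measure of $E\cap\overline{D_t}$ relative to $D_{4t}$, let $\gamma_t$ be its mass, and let $\omega_t\le1$ be its Green potential in $D_{4t}$. Off a polar set, $\omega_t$ is the probability of hitting $E\cap\overline{D_t}$ before leaving $D_{4t}$. The formula for the Green function of a disk shows that
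\begin{equation}\label{e:pot}
\norm{\omega_t}_{L^1}+\norm{\nabla\omega_t}_{L^1}\lesssim\gamma_t.
\end{equation}
For $t\le1/16$, put $a_t=\sup_{D_t}h_{8t}$.

\smallskip
\emph{Step 1: Two lower bounds for $\cN$.}
A path from $x\in D_{3t/4}$ to $\partial D_t$ has $R\ge t/4$, and so $e_ze_0\ge1/(2|x|)$. Thus $h_t(x)/|x|\le2\Ex_x[e_ze_0]$, and \eqref{e:flux} gives
\begin{equation}\label{e:N1}
\int_{\partial\Omega\cap D_{t/2}}\frac{\partial_nh_t(\xi)}{|\xi|}\,ds(\xi)\lesssim\cN.
\end{equation}
Let $t\le1/16$. In $D_{4t}$, write $h_{8t}$ as its least harmonic majorant $u$ minus the Green potential of $\mu=\Delta h_{8t}$. Since $h_{8t}=0$ on $E$, integration against $\lambda_t$ gives
\[
\int u\,d\lambda_t=\int_{D_{4t}}\omega_t\,d\mu\le\mu(D_{4t}).
\]
Harnack's inequality shows that $u\gtrsim a_t$ on $\overline{D_t}$. By \eqref{e:N1}, we conclude that
\begin{equation}\label{e:N2}
\gamma_ta_t\lesssim\cN.
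\end{equation}

\smallskip
\emph{Step 2: The boundary away from $w$.}
From now on, $2^{-8}\le t\le1/2$. Differentiating $2\pi G(x,w)=\Ex_x\log|X_\tau-w|-\log|x-w|$ gives
\[
V(x):=-4\pi\,\partial_{\bar w}G(x,w)\big|_{w=0}=\Ex_x\big[1/\overline{X_\tau}\big]-1/\bar x.
\]
By \eqref{e:schiffer}, $\pi K(\cdot,0)=\partial V$ away from $0$. Since $V=0$ on $\partial\Omega$, Cauchy's formula for $K(\cdot,0)$ reads
\begin{equation}\label{e:cauchy}
4\pi^2K(z,0)=\int_{\partial\Omega}\frac{\partial_nV(\xi)}{z-\xi}\,ds(\xi).
\end{equation}
Let $\sigma$ be the exit time from $D(x,|x|/2)$. By optional stopping, $1/\bar x=\Ex_x[1/\overline{X_{\sigma\wedge\tau}}]$. The paths with $\tau\le\sigma$ therefore cancel in $V(x)$, and
\[
|V(x)|\le\Ex_x\Big[\Big(\frac1{|X_\tau|}+\frac2{|x|}\Big)\mathbf 1_{\{R\ge|x|/2\}}\Big].
\]
If $|x|\ge t/2$ and $R\ge|x|/2$, then $|x-z|\le2^{12}R$. Hence
\[
|V(x)|/|x-z|\le2\Ex_x[e_ze_0],\qquad|x|\ge t/2.
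\]
Fix a cutoff $\theta\in C_c^\infty(D_t)$ equal to $1$ on $D_{t/2}$, and set $\varphi(\xi)=\theta(\xi)/(z-\xi)$. By \eqref{e:flux}, the part of \eqref{e:cauchy} with the factor $1-\theta$ is $O(\cN)$. Since $\partial_nG$ is the Poisson kernel, the other part equals $-4\pi\,\db H\varphi(0)$. Here $H$ is the harmonic replacement in $\Omega$, as in Section \ref{s:prelim}, applied to complex functions. Thus
\[
|K(z,0)|\lesssim\cN+|\db H\varphi(0)|.
\]

\smallskip
\emph{Step 3: The boundary near $w$.}
The function $W=H\varphi-\varphi$ is bounded and vanishes on $E$. It is harmonic in $\Omega\cap D_{t/2}$, because $\varphi$ is analytic in $D_{t/2}$. Therefore
\[
|W|\lesssim h_{t/2}\ \text{ in }D_{t/2},\qquad|\nabla W|\lesssim\partial_nh_{t/2}\ \text{ on }\partial\Omega\cap D_{t/2}.
\]
Moreover, $\db W=\db H\varphi$ in $D_{t/2}$, and this function is antianalytic in $\Omega\cap D_{t/2}$. Fix $\theta_1\in C_c^\infty(D_{t/16})$ equal to $1$ on $D_{t/32}$, and apply the conjugate Cauchy--Pompeiu formula to $\theta_1\db W$ on $\Omega$. The boundary term is $O(\cN)$ by \eqref{e:N1}. With $b(\xi)=\partial\theta_1(\xi)/(\pi\bar\xi)\in C_c^\infty(D_{t/16})$, we obtain
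\[
|\db H\varphi(0)|\lesssim\cN+|I|,\qquad I=\int_\C b\,\db W\,dA=\int_\C b\,\db H\varphi\,dA.
\]

\smallskip
\emph{Step 4: Two bounds for $I$.}
Integrating by parts in the first expression gives $|I|\lesssim\sup_{D_{t/16}}|W|\lesssim a_{t/16}$.

For the second bound, let $\beta=b*(\pi\bar\xi)^{-1}$. Then $\beta$ is smooth, $|\beta|\lesssim1$, and $\partial\beta=b$. Both $\beta-H\beta$ and $H\varphi-\omega_t\varphi$ vanish a.e.\ on $E$, so they belong to $W_0^{1,2}(\Omega)$. Their gradients are thus orthogonal to the gradients of harmonic functions in $\Omega$, and
\[
4I=\int_\C\nabla\beta\cdot\nabla H\varphi\,dA=\int_\C\nabla H\beta\cdot\nabla(\omega_t\varphi)\,dA=-\int_\C H\beta\ \Delta(\omega_t\varphi).
\]
By \eqref{e:pot}, the measure $\Delta(\omega_t\varphi)=-\varphi\lambda_t+2\nabla\omega_t\cdot\nabla\varphi+\omega_t\Delta\varphi$ has total variation $O(\gamma_t)$. Since $|H\beta|\lesssim1$, we get $|I|\lesssim\gamma_t$. Altogether,
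\begin{equation}\label{e:two}
|K(z,0)|\lesssim\cN+\min\{\gamma_t,a_{t/16}\},\qquad2^{-8}\le t\le1/2.
\end{equation}

\smallskip
\emph{Step 5: Choice of the radius.}
Let $s=2^{-8}$. If $a_s\ge1/2$, then $\gamma_s\lesssim\cN$ by \eqref{e:N2}, and we take $t=s$ in \eqref{e:two}. Otherwise, $\omega_{8s}\ge1-h_{8s}>1/2$ a.e.\ on $D_s$. Then $\gamma_{8s}\gtrsim1$ by \eqref{e:pot}, so $a_{8s}\lesssim\cN$ by \eqref{e:N2}. In this case, we take $t=128s=1/2$.
\end{proof}

\subsection{The embedding}
The first inequality below is related to the crossing estimates of Lyons and Zheng \cite{LZ88}. Our use of it is modeled on the maximal inequality argument for trees in \cite{NPSS06}, and its proof uses Maz'ya's truncation method \cite{Maz11}.

\begin{lemma}\label{l:osc}
If $\Psi\in C^\infty(\overline\Omega)$ is real, and $F\ge0$ is lower semicontinuous on $\C$, then
\[
\Ex^\ep\big[(\osc_\Gamma\Psi)^2\big]\lesssim\norm{\nabla\Psi}_{L^2(\Omega)}^2,\qquad\Ex^\ep\big[R^2\inf\nolimits_\Gamma F^2\big]\lesssim\norm F_{L^2}^2.
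\]
\end{lemma}

\begin{proof}
Write $\Psi=v+u$, where $v$ is harmonic and $u=0$ on $\partial\Omega$. The energies of $v$ and $u$ add up to that of $\Psi$. By Doob's inequality, It\^o's isometry, and \eqref{e:occ},
\[
\Ex^\ep\sup_{t\le\tau}|v(X_t)-v(X_0)|^2\lesssim\Ex^\ep\int_0^\tau|\nabla v(X_t)|^2\,dt\le\int_\Omega|\nabla v|^2\,dA.
\]
For $j\in\mathbb Z$, the set $S_j=\{|u|\ge2^j\}$ is compact in $\Omega$. Off a polar set, the probability that $\Gamma$ meets $S_j$ is the Green potential of the equilibrium measure of $S_j$. Since the Green potential of $\nu_\ep$ is at most $1$, Fubini's theorem gives
\[
\Ex^\ep\mathbf 1_{\{\Gamma\cap S_j\ne\emptyset\}}\le\operatorname{cap}(S_j,\Omega)\le4^{1-j}\int_{\{2^{j-1}<|u|<2^j\}}|\nabla u|^2\,dA.
\]
In the last step we tested the capacity with $\min\{1,(2^{1-j}|u|-1)_+\}$. Multiplying by $4^{j+1}$ and summing gives $\Ex^\ep\sup_\Gamma|u|^2\le16\int|\nabla u|^2\,dA$. This proves the first inequality.

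Let $O=\{F>\lambda\}$, and let $\sigma$ be the exit time from the open set $O\cap\Omega$. By Doob's inequality and \eqref{e:occ},
\[
\Ex^\ep\big[R^2\mathbf 1_{\{\Gamma\subset O\}}\big]\le4\,\Ex^\ep\sup_{t\le\sigma}|X_t-X_0|^2\lesssim\Ex^\ep\sigma\le|O|.
\]
Integration against $2\lambda\,d\lambda$ proves the second inequality.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:emb}]
By Fatou's lemma, we may assume that $f\in C_c^\infty(\C)$. Let $\Psi=f*|\cdot|^{-1}$ and $F=M(f+|\nabla\Psi|)$. By Plancherel's theorem, both $\nabla\Psi$ and $F$ have $L^2$ norm $O(\norm f_{L^2})$. In view of Lemma \ref{l:osc}, it suffices to prove that
\begin{equation}\label{e:path}
\int_{D(x,2^{13}R)}\frac{f(z)}{|x-z|}\,dA(z)\le\osc_\Gamma\Psi+CR\inf\nolimits_\Gamma F,\qquad x\in\Gamma,
\end{equation}
and to apply this at $x=X_0$ and $x=X_\tau$.

Let $\rho=\mathbf 1_{D(0,R)}/(\pi R^2)$. The function $\rho*|\cdot|^{-1}$ is $O(1/R)$. Since $\rho$ is radial, it equals $|y|^{-1}+O(R^2|y|^{-3})$ for $|y|\ge2R$. Therefore
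\[
\frac{\mathbf 1_{\{|y|<2^{13}R\}}}{|y|}\le\frac1{|y|}-\big(\rho*|\cdot|^{-1}\big)(y)+\frac{CR^2}{(R+|y|)^3}.
\]
Convolving with $f$, we bound the left side of \eqref{e:path} by
\begin{equation}\label{e:path2}
\Psi(x)-\rho*\Psi(x)+CR\inf\nolimits_\Gamma F.
\end{equation}

Rotate so that the projection of $\Gamma$ to the real axis is an interval $J$ of length $R$. Let $Q\supset\Gamma$ be the closed axis-parallel square with center $x$ and side $2R$, and let $Q'$ be the part of $Q$ lying over $J$. Every vertical segment across $Q'$ meets $\Gamma$. Integrating $|\nabla\Psi|$ along these segments shows that the mean of $\Psi$ over $Q'$ is at least
\[
\min\nolimits_\Gamma\Psi-R^{-1}\int_Q|\nabla\Psi|\,dA.
\]
By the Poincar\'e inequality on $Q$, this mean differs from $\rho*\Psi(x)$ by at most $CR^{-1}\int_Q|\nabla\Psi|\,dA$. Hence $\rho*\Psi(x)\ge\min_\Gamma\Psi-CR\inf_\Gamma F$. Inserting this in \eqref{e:path2} proves \eqref{e:path}.
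\end{proof}

\section{Remarks and Consequences}\label{s:RC}

We first prove Theorem \ref{thm:Brennan}, starting from the connected case.

\begin{lemma}\label{l:conn}
If $2<q<4$ and $E$ is connected and unbounded, then $[\Omega]_q\le C_q$.
\end{lemma}

\begin{proof}
Let $\mathcal S$ be the class of normalized univalent functions on $\mathbb D$. We use the bound
\begin{equation}\label{e:brennan}
\sup_{f\in\mathcal S}\int_{\mathbb D}|f'|^t\,dA<\infty,\qquad t\in\{2-q',\,2-q\}.
\end{equation}
For $t=2-q'\in(0,2/3)$, this is classical \cite[Chapter 8]{Pom92}. For $t=2-q$, it is Brennan's conjecture \cite{Ope26,BIPS26} in uniform form. Indeed, the signed area inequality and the radial identity in \cite[Section 2]{BIPS26}, with $k=1$ and no cutoff, give
\[
\int_{\mathbb D}|z|^{q-2}(4|z|^2-q)|f'(z)|^{2-q}\,dA(z)\le0
\]
for $f$ univalent near $\overline{\mathbb D}$. The distortion theorem, dilation, and Fatou's lemma then yield \eqref{e:brennan}.

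Each component of $\Omega$ is the image of a conformal map $\psi$ on $\mathbb D$. Let $a$ be the center of the top half of a Carleson box $Q$. Applying \eqref{e:brennan} to the Koebe transform of $\psi$ at $a$ gives $\int_Q|\psi'|^t\,dA\lesssim|Q||\psi'(a)|^t$ for both values of $t$. Thus \eqref{e:Bp} holds for $p=q'$ with a uniform constant. The Bekoll\'e--Bonami theorem bounds $\Pi_\Omega$ on $L^{q'}$ uniformly, and Proposition \ref{p:small} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Brennan}]
First suppose that $E$ is $\eta$-connected at all scales, with $\eta<1/8$. Then $E$ is uniformly perfect with an absolute constant. We show that $[\Omega]_q\le C_q$ if $\eta$ is small.

Fix $B=D(x,r_B)$, normalize $r_B=1$, and write $h=h_B$. Chains at scale $8$ show that $\tilde E=\{\delta\le8\eta\}\cup(\C\setminus3B)$ is connected. Let $\tilde h$ be the function $h_{\frac34B}$ for the open set $\C\setminus\tilde E$. By \eqref{e:holder} and the maximum principle, $h\le\tilde h+C\eta^\alpha$ on $\frac32B$. Since $E\subset\tilde E$, Lemma \ref{l:conn} and \eqref{e:enlarge} give $\|\tilde h/\delta\|_{L^q(\frac98B)}\lesssim1$. If $\eta^\alpha\le2^{-N}$, it follows that
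\[
\sum_{j=6}^{N+5}2^{jq}\int_{\frac98B\cap\{\delta<6\cdot2^{-j}\}}h^q\,dA\lesssim\int_{\frac98B}(\tilde h/\delta)^q\,dA+2^{Nq}\eta^{\alpha q}\lesssim1.
\]
Choose $\rho=2^{-j}$ so that the corresponding term is $O(1/N)$. Let $B_i$ be the disks of radius $2\rho$ centered at a maximal $\rho$-separated subset of $E\cap D(x,1+\rho)$. They cover $B\cap\{\delta<\rho\}$, and their triples lie in $\frac98B$ and have bounded overlap. By subharmonicity,
\[
\sum_i\rho^{2-q}\big(\sup\nolimits_{2B_i}h\big)^q\lesssim1/N.
\]
For $\ep>0$, let
\[
I_\ep=\sup_{B'}\ r_{B'}^{q-2}\int_{B'\cap\{\delta>\ep r_{B'}\}}(h_{B'}/\delta)^q\,dA<\infty,
\]
where $B'$ runs over boundary disks. Use $h/\delta\le1/\rho$ where $\delta\ge\rho$, and \eqref{e:max} on each $B_i$. This gives $I_\ep\le\pi2^{(N+5)q}+CN^{-1}I_\ep$. Take $N\ge2C$ and let $\ep\to0$ to get $[\Omega]_q\le C_q$.

In general, suppose that $E$ is $\eta$-connected at all scales up to $6r_B$. Then $E\cup(\C\setminus3B)$ is $\eta$-connected at every scale, and it produces the same function $h_B/\delta$ on $B$. So $\Omega$ is reduced, its boundary points are regular, and the bound in \eqref{e:H} holds for such $B$. Under the first hypothesis, this covers all boundary disks. Under the second, it covers the small ones. Repeated use of ($*$) then covers those with $r_B\le\diam\Omega$, and $h_B=0$ on $B$ for the rest. Theorem \ref{thm:summ} completes the proof.
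\end{proof}

\begin{example}\label{ex:sector}
Let $1<\alpha\le2$, $\psi(z)=(1-z)^{-\alpha}$, and $p=2\alpha/(\alpha+1)$. As observed in \cite{GSSW26}, $|\psi'|$ satisfies the necessary condition of that paper, but not \eqref{e:Bp}. By Theorem \ref{thm:weak}, $\Pi_{\psi(\mathbb D)}$ is not of weak-type $(p,p)$. Thus their sufficient condition on the maximal function is strictly stronger than their necessary condition, which answers a question they raised.
\end{example}

Although $\Pi_\Omega$ may be unbounded on $L^p(\Omega)$ for all $p\ne2$, Theorem \ref{thm:L2} shows that a change of density always restores the full range.

\begin{corollary}
Let $\Omega\subset\C$ be any open set.
\begin{itemize}
\item[I.] For every complex Banach space $Y$, $\Pi_\Omega$ is bounded on $L^2(\Omega;Y)$ with norm at most $C_0$.
\item[II.] Every positive $f\in L^2(\Omega)$ has a majorant $v$ with $\norm v_{L^2}\le2\norm f_{L^2}$ such that $\Pi_\Omega^+$ is bounded on $L^p(\Omega,v^{2-p})$ with norm at most $2C_0$, for all $1\le p<\infty$.
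\end{itemize}
\end{corollary}

\begin{proof}
Part I follows from $\norm{\Pi_\Omega f(z)}_Y\le\Pi_\Omega^+(\norm f_Y)(z)$. For II, use the Rubio de Francia series $v=\sum_{n\ge0}(2C_0)^{-n}(\Pi_\Omega^+)^nf$, which satisfies $\Pi_\Omega^+v\le2C_0v$. The operator $v^{-1}\Pi_\Omega^+(v\,\cdot)$ has norm at most $2C_0$ on $L^\infty$ and, by symmetry, on $L^1(\Omega,v^2)$. Now interpolate.
\end{proof}

\begin{remark}\label{r:C2}
Theorem \ref{thm:L2} fails for the shells $\Omega_\ep=\{1-\ep<|z|<1\}\subset\C^2$. Let $J_\ep$ be radial extension from the unit sphere to $\Omega_\ep$, normalized to be an $L^2$ isometry. By Hartogs' theorem, the monomials span $A^2(\Omega_\ep)$, so $J_\ep^*\Pi_{\Omega_\ep}J_\ep$ converges strongly to the Szeg\H o projection $S$. A uniform bound for $\Pi^+_{\Omega_\ep}$ would give $\norm{\max_j|Sf_j|}_{L^2}\lesssim\norm{\max_j|f_j|}_{L^2}$ for all finite families. However, the Szeg\H o kernel is not integrable. For each $N$ and each point of the sphere, there is therefore a function $f$ with $|f|\le1$ and $|Sf|>N$ near that point. By compactness, this contradicts the last inequality.
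\end{remark}

\section{Appendix}

The following lemma was used in the proof of Theorem \ref{thm:summ}.

\begin{lemma}\label{l:tail}
Let $\Omega$ be reduced, $E$ compact, $2<s\le\infty$, and $[\Omega]_s<\infty$. The restriction of $|K|$ to the complement of $\Omega'\times\Omega'$ defines a bounded operator on $L^t(\Omega)$ for $s'<t<s$. If $s=\infty$, this operator is of weak-type $(1,1)$, and its kernel satisfies \eqref{e:size}.
\end{lemma}

\begin{proof}
Here constants may depend on $\Omega$. Normalize $0\in E$ and $d=1$, so that $|w|\ge4$ on $\Omega\setminus\Omega'$. Put
\[
\phi(z)=(1+|z|)^{-2},\qquad\Phi(z)=\max_{|\zeta|=4}|K(z,\zeta)|.
\]
Functions in $A^2(\Omega)$ are analytic for $|z|>1$ and vanish to second order at infinity. The maximum principle gives $|K(z,w)|\lesssim\Phi(z)\phi(w)$ for $|w|\ge4$, and $\Phi(z)\lesssim\phi(z)$ for $|z|\ge2$. For $|z|<2$, Lemma \ref{l:T} and Harnack's inequality give $\Phi(z)\lesssim G(z,4)/\delta(z)$.

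By Lemma \ref{l:necUP}, $G(\cdot,4)\in\cH(D(0,4))$. Covering $E$ by finitely many boundary disks and using \eqref{e:max}, we get $\Phi\in L^s(D(0,2))$. Thus $\Phi\in L^t$ for $1<t\le s$, and $\Phi\lesssim\phi$ if $s=\infty$. The restricted kernel is at most a multiple of $\Phi(z)\phi(w)+\phi(z)\Phi(w)$. All assertions follow, since $\phi\in L^{1,\infty}\cap L^\infty$ and $\phi(z)\phi(w)\le|z-w|^{-2}$.
\end{proof}

\end{document}
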